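\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\cA{\mathcal{A}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\cY{\mathcal{Y}}
\def\R{\mathbb{R}}
\def\Ex{\mathbb{E}}
\def\dx{\,\mathrm{d}x}
\def\vol{\operatorname{vol}}

\begin{document}

\title[Recovery of elliptic solution operators]
{A recovery of elliptic solution operators from a fixed number
of solutions based on subspace decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Operator learning asks how many solutions of an elliptic equation
with unknown, rough coefficients have to be observed to determine
its solution operator up to an error $\varepsilon$. The known bounds
grow at least like a power of $\log(1/\varepsilon)$, and the
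polylogarithmic ones require symmetry or access to the adjoint
equation. We show that a fixed number of explicitly given or random
right-hand sides suffices for all $\varepsilon$, for arbitrary
bounded measurable coefficients and without the adjoint. The
recovery is H\"older stable with respect to errors in the data.
The proof rests on the localization of fine scale functions by an
additive Schwarz iteration.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Operator learning seeks to reconstruct the solution operator $G$ of
a differential equation with unknown coefficients from pairs
$(f,Gf)$. Its basic theoretical question is how many such pairs are
needed for an accuracy $\varepsilon$. For elliptic equations with
bounded measurable coefficients, the answers go back to the peeling
algorithm of Lin, Lu, and Ying \cite{LLY}. Boull\'e and Townsend
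\cite{BT} proved a bound that is algebraic in $1/\varepsilon$ for
random right-hand sides, and Boull\'e, Halikias, and Townsend
\cite{BHT} a polylogarithmic one. The best bound known to us is that
of Sch\"afer and Owhadi \cite{SO}, who need
$O(\log^{d+1}(1/\varepsilon))$ specially designed right-hand sides
in $d$ space dimensions. These methods use either the symmetry of the
equation or solutions of its adjoint, which an experiment usually
cannot supply. How a nonsymmetric operator can be learned
efficiently without its adjoint is the question raised by Boull\'e,
Halikias, Otto, and Townsend \cite{BHOT}, whose partial answer has an
algebraic rate. To our knowledge, it has thus remained open whether
the adjoint is needed, and whether the number of pairs has to grow
with the accuracy at all.

We show that the answer to both questions is no. There are explicit
right-hand sides $f_1,\ldots,f_m$, depending only on the domain and
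on the ellipticity and stability bounds, such that the solution
operators of any two equations of the class satisfy
\begin{equation}\label{intro}
\|G-G'\|_{L_2\to L_2}\le C\max_{1\le i\le m}\|Gf_i-G'f_i\|_{L_2}^{\alpha}
\end{equation}
with an exponent $\alpha>0$. An approximation of $G$ of this quality
can be computed from perturbed data by convex minimization. For each
single equation, a fixed number of samples of a Mat\'ern field serves
the same purpose. The price is that the few solutions have to be
observed with the accuracy $\varepsilon^{1/\alpha}$. Our $m$ is large
and our $\alpha$ small. We do not determine their optimal values, and
we do not claim a running time comparable to that in \cite{SO}.

Our main tool is the idea of Kornhuber, Peterseim, and Yserentant
\cite{KPY} to run a subspace decomposition method in the kernel of a
local projection. It converges at a fixed rate but moves information
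only by one layer of cells per step. This yields the exponential decay
discovered by M\r{a}lqvist and Peterseim \cite{MP}; for constraints on
cell averages, see Owhadi \cite{Owhadi}. We apply the argument on all
scales. It shows that, on a small cube, the influence of the coarser
scales and of distant sources can be removed by a few linear
conditions on a combination of the observed solutions. The remaining
combinations reproduce any other solution on most of the subcubes.
The number of conditions is controlled by a determinant argument of
the kind used by Colding and Minicozzi \cite{CM} and Li \cite{Li} to
count harmonic functions. The use of a few global solutions as local
shape functions is inspired by Owhadi and Zhang \cite{OZ}, and we glue
them together as in the partition of unity method \cite{BM}. The
treatment of random data follows the analysis of randomized range
finders \cite{HMT}, which have been applied in \cite{BS}, \cite{CLLW}
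to the local spaces of Babu\v{s}ka and Lipton \cite{BL}.

The estimate (\ref{intro}) also bears on the identification of
coefficients from interior data. The results of Alessandrini
\cite{Alessandrini} and of Bonito, Cohen, DeVore, Petrova, and Welper
\cite{BCDPW} concern scalar coefficients with some smoothness. Bal and
Uhlmann \cite{BU} recover sufficiently regular matrix coefficients
from finitely many solutions, whose boundary values in general have to
be adapted to the coefficients. It follows from (\ref{intro}) that one
finite set of experiments identifies every symmetric, merely
measurable coefficient matrix with given ellipticity bounds.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The equation and the recovery of its solution operator}
\label{sec2}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain.
Functions on $\Omega$ are real valued and are extended by zero. We
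write $\|\cdot\|_{0,D}$ and $|\cdot|_{1,D}$ for the $L_2$-norm and the
$H^1$-seminorm over a set $D$, and omit $D$ if it is $\Omega$. The
$L_2$-inner product is $(\cdot,\cdot)$, the norm dual to $|\cdot|_1$
on $H_0^1(\Omega)$ is $\|\cdot\|_{-1}$, and $|\cdot|$ is the euclidean
or the spectral norm. We consider bilinear forms
\begin{equation}\label{form}
a(u,v)=\int_\Omega A\nabla u\cdot\nabla v+(B\cdot\nabla u+\gamma u)\,v\dx
\end{equation}
with measurable coefficients. The matrix $A$ need not be symmetric.
Fix $M\ge2$. We call the form \emph{admissible} if, almost everywhere,
\begin{equation}\label{ell}
\xi\cdot A\xi\ge M^{-1}|\xi|^2\ \ \text{for }\xi\in\R^d,
\qquad |A|,\,|B|,\,|\gamma|\le M,
\end{equation}
and if for all $f^*\in H^{-1}(\Omega)$ the problem
\begin{equation}\label{bvp}
a(u,v)=f^*(v),\quad v\in H_0^1(\Omega),
\end{equation}
has a unique solution $u\in H_0^1(\Omega)$, with
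$|u|_1\le M\|f^*\|_{-1}$. For $B=0$ and $\gamma=0$, the second
requirement follows from the first. Indefinite problems are allowed.
The solution operator $G$ maps $f\in L_2(\Omega)$ to the solution for
$f^*=(f,\cdot)$. The norm $\|G\|$ is that of an operator from
$L_2(\Omega)$ to itself.

Our right-hand sides depend on three positive integers $b$, $\ell$,
and $s$. For $k\ge1$ let
\begin{equation}\label{scales}
r_k=b^{-k},\qquad h_k=r_k/\ell .
\end{equation}
The \emph{cells} of level $k$ are the cubes $h_k(z+(0,1)^d)$,
$z\in\mathbb{Z}^d$, and the \emph{inner} cells are those contained in
$\Omega$. The \emph{color} of a cell is the residue class of $z$ modulo
$5b\ell$. There are $m=(5b\ell)^d$ colors. For $c\in\R^m$, let $g_k(c)$
be the function that takes the value $c_i$ on the inner cells of level
$k$ and color $i$ and vanishes elsewhere. We set
\begin{equation}\label{rhs}
f_c=\sum_{k=1}^\infty b^{-sk}g_k(c),\qquad u_c=Gf_c,
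\end{equation}
and denote by $f_1,\ldots,f_m$ the functions $f_c$ that belong to the
unit vectors. They are bounded and nonnegative, and each of them
repeats one periodic pattern on all scales. Our main result reads as
follows.

\begin{theorem}\label{main}
The integers $b,\ell,s$ and constants $\alpha>0$ and $C$ can be chosen,
depending only on $\Omega$ and $M$, such that the following holds. From
functions $\widetilde u_1,\ldots,\widetilde u_m\in L_2(\Omega)$ and a
number $\delta>0$ one can construct a linear operator $\widetilde G$ of
finite rank with
\begin{equation}\label{mainest}
\|G-\widetilde G\|\le C\delta^\alpha
\end{equation}
for every admissible form whose solution operator satisfies
\begin{equation}\label{data}
\|Gf_i-\widetilde u_i\|_0\le\delta,\quad i=1,\ldots,m.
\end{equation}
The construction consists in the solution of finite dimensional convex
minimization problems, whose number and dimension grow polynomially in
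$1/\delta$.
\end{theorem}

The proof occupies the next three sections. No derivatives of the
solutions have to be observed. Their averages over a grid of width
proportional to $\delta$ are sufficient data. The theorem contains the
announced stability and uniqueness statement.

\begin{corollary}\label{cor}
The estimate {\rm(\ref{intro})} holds for any two admissible forms.
If $Gf_i=G'f_i$ for $i=1,\ldots,m$, the forms coincide. If moreover $A$
and $A'$ are symmetric, then $A=A'$, $B=B'$, and $\gamma=\gamma'$ almost
everywhere.
\end{corollary}

\begin{proof}
Let $\widetilde u_i=Gf_i$ and $\delta>\max_i\|Gf_i-G'f_i\|_0$. Both
forms satisfy (\ref{data}), so that $\|G-G'\|\le2C\delta^\alpha$. If
$G=G'$, then $a=a'$, because $L_2(\Omega)$ is dense in $H^{-1}(\Omega)$.
For $\phi\in C_0^\infty(\Omega)$, $v=\phi\cos(\lambda\xi\cdot x)$, and
$w=\phi\sin(\lambda\xi\cdot x)$,
\begin{displaymath}
\lim_{\lambda\to\infty}\lambda^{-2}\big(a(v,v)+a(w,w)\big)
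=\int_\Omega\phi^2\,\xi\cdot A\xi\dx .
\end{displaymath}
The form therefore determines a symmetric $A$. Inserting functions $u$
that are affine on the support of $v$ into (\ref{form}), one then
obtains $\gamma$ and $B$.
\end{proof}

Fewer than $d$ right-hand sides can never have this property. In that
case there is a measurable unit vector field $\xi$ that is orthogonal to
the gradients of all the corresponding solutions of the Poisson
equation, and $A=I$ and $A=I+\xi\xi^T$ produce the same data.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Localization}
\label{sec3}

In this and the next section, the constants hidden in $\lesssim$ depend
only on $\Omega$ and $M$, and not on $b$, $\ell$, or $s$. Cubes are open
and parallel to the axes, and $\lambda D$ is the cube $D$ dilated by the
factor $\lambda$ about its center. If $D$ has side length $r\le1$ and is
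not contained in $\Omega$, a fixed fraction of $3D$ lies outside the
Lipschitz domain $\Omega$. The Poincar\'e inequality then gives
\begin{equation}\label{fried}
\|v\|_{0,D}\lesssim r\,|v|_{1,3D},\quad v\in H_0^1(\Omega).
\end{equation}
By (\ref{ell}), there is an $r_*>0$ depending only on $M$ such that
\begin{equation}\label{coer}
a(v,v)\ge\frac1{2M}\,|v|_1^2\quad\text{if}\quad\|v\|_0\le r_*|v|_1 .
\end{equation}
Let $H(D)$ consist of the functions in $H_0^1(\Omega)$ that vanish
outside $D$. We say that $Lv=g$ on $D$ if $a(v,w)=(g,w)$ for all
$w\in H(D)$. If the side length $r$ of $D$ is sufficiently small,
(\ref{coer}) applies on $H(D)$. There is then a unique $G_Dg\in H(D)$
with $LG_Dg=g$ on $D$, and
\begin{equation}\label{local}
|G_Dg|_1+r^{-1}\|G_Dg\|_0\lesssim r\,\|g\|_{0,D}.
\end{equation}

Consider now any Cartesian grid of cells of side length $h$. Let $\cS$
be the span of the characteristic functions of the inner cells and $\Pi$
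the $L_2$-orthogonal projection onto $\cS$. By the Poincar\'e inequality
and (\ref{fried}), all cells $t$ satisfy
\begin{equation}\label{approx}
\|v-\Pi v\|_{0,t}\lesssim h\,|v|_{1,3t},\quad v\in H_0^1(\Omega).
\end{equation}
We assume that $h$ is so small that (\ref{coer}) applies on the kernel
\begin{displaymath}
\cV=\{v\in H_0^1(\Omega)\,|\,\Pi v=0\}.
\end{displaymath}
Replacing the characteristic function of each inner cell $t$ by a scaled
bubble function in $H_0^1(t)$ with mean value one, we obtain a linear
operator $E:\cS\to H_0^1(\Omega)$ with
\begin{equation}\label{bubble}
\Pi Eg=g,\qquad \|Eg\|_{0,t}+h\,|Eg|_{1,t}\lesssim\|g\|_{0,t}.
\end{equation}

Let $\varphi_i$ be the multilinear hat functions of the grid, let
$\omega_i$ be the cubes of $2^d$ cells on which they are positive, and
let $\cV_i=\cV\cap H(\omega_i)$. We equip $\cV$ with the inner product
$\langle v,w\rangle=(\nabla v,\nabla w)$, denote the orthogonal
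projection onto $\cV_i$ by $P_i$, and define $\cA:\cV\to\cV$ by
$\langle\cA v,w\rangle=a(v,w)$. The additive Schwarz operator is
\begin{equation}\label{schwarz}
T=P\cA,\qquad P=\sum_iP_i .
\end{equation}
The next two lemmas carry the argument of \cite{KPY} over to this
nonsymmetric setting.

\begin{lemma}[cf.\ Kornhuber, Peterseim, and Yserentant \cite{KPY}]
\label{contraction}
There are $\omega>0$ and $q\in(0,1)$, depending only on $\Omega$ and $M$,
such that
\begin{equation}\label{rate}
|(I-\omega T)^\nu v|_1\lesssim q^\nu|v|_1,\quad v\in\cV,\ \nu=0,1,\ldots
\end{equation}
\end{lemma}

\begin{proof}
A function $v\in\cV$ is the sum of the functions
$v_i=\varphi_iv-E\Pi(\varphi_iv)\in\cV_i$. By (\ref{bubble}) and
(\ref{approx}),
\begin{displaymath}
\sum_i|v_i|_1^2\lesssim|v|_1^2+h^{-2}\|v\|_0^2\lesssim|v|_1^2 .
\end{displaymath}
Hence $|v|_1^2=\sum_i\langle P_iv,v_i\rangle
\lesssim\langle Pv,v\rangle^{1/2}|v|_1$. Conversely,
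$|P_iv|_1\le|v|_{1,\omega_i}$ implies
$\langle Pv,v\rangle\le2^d|v|_1^2$. The inner product
$[v,w]=\langle P^{-1}v,w\rangle$ is therefore uniformly equivalent to
the given one. As $[Tv,v]=a(v,v)\gtrsim[v,v]$ and
$[Tv,Tv]\lesssim[v,v]$, the operator $I-\omega T$ is, for a sufficiently
small $\omega$, a uniform contraction in the associated norm.
\end{proof}

We write $Lv\in\cS$ on $D$ if $Lv=g$ on $D$ for some $g\in\cS$.

\begin{lemma}\label{decay}
Let the cube $D$ be composed of cells, and let $D'$ arise from $D$ by
adding $\ell\ge3$ layers of cells. If $v\in H_0^1(\Omega)$ satisfies
$Lv\in\cS$ and $\Pi v=0$ on $D'$, then
\begin{equation}\label{decayest}
|v|_{1,D}+h^{-1}\|v\|_{0,D}\lesssim q^\ell\,|v|_{1,D'} .
\end{equation}
\end{lemma}

\begin{proof}
Let $D_j$ be the cube $D'$ without its outer $j$ layers. Let $\chi$ be a
cutoff function with $|\nabla\chi|\lesssim h^{-1}$ that is one on $D_2$
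and zero outside $D_1$. The function $y_2=\chi v-E\Pi(\chi v)$ lies in
$\cV$ and coincides with $v$ on $D_2$. By (\ref{approx}) and
(\ref{bubble}), $|y_2|_1\lesssim|v|_{1,D'}$.

Let $y_{j+1}=(I-\omega T)y_j$, and assume that $y_j=v$ on $D_j$. If
$\omega_i\subseteq D_j$, then $a(y_j,w)=a(v,w)=0$ for all $w\in\cV_i$,
because these $w$ are $L_2$-orthogonal to $\cS$. Thus $P_i\cA y_j=0$.
The other $\omega_i$ do not meet $D_{j+1}$, so that $y_{j+1}=v$ on
$D_{j+1}$. By induction and (\ref{rate}),
\begin{displaymath}
|v|_{1,D_{\ell-1}}\le|y_{\ell-1}|_1\lesssim q^\ell|v|_{1,D'} .
\end{displaymath}
The bound for the $L_2$-norm over $D=D_\ell$ follows from (\ref{approx}).
\end{proof}

A solution with a piecewise constant right-hand side is thus determined
on $D$, up to an exponentially small error, by its cell averages on $D'$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
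\section{Local approximation by the observed solutions}
\label{sec4}

We first fix the parameters. By the theorem of Meyers \cite{Meyers}, see
\cite{Groeger} for Lipschitz domains, there is an exponent $\varrho>2$,
depending only on $\Omega$ and $M$, such that
$\|\nabla u\|_{L_\varrho}\lesssim\|\operatorname{div}A\nabla u\|_0$ for
$u\in H_0^1(\Omega)$. With H\"older's inequality, this gives a
$\beta\in(0,1]$ such that
\begin{equation}\label{morrey}
|Gf|_{1,D}\lesssim r^\beta\|f\|_0
\end{equation}
for all admissible forms and all cubes $D$ of side length $r\le1$. We set
\begin{equation}\label{param}
p=\Big\lceil\frac{4d+2}{\beta}\Big\rceil,\qquad
s=d+3+p\,(d+2),\qquad
\ell=\Big\lceil\frac{2s\log b}{\log(1/q)}\Big\rceil .
\end{equation}
Then $s\ge2d+6$ and $q^\ell\le b^{-2s}$. The base $b$ is chosen last. It
has to be so large that Section~\ref{sec3} applies on all levels and
that the finitely many inequalities hold that are claimed below for
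large $b$. This is possible because $p$ and $s$ do not depend on $b$ and
$\ell$ grows only like $\log b$. We abbreviate
\begin{equation}\label{abbrev}
n=(7\ell)^d,\qquad\Lambda=b^{d+2},\qquad\mu_k=b^{-s(k+1)}r_k^{1+d/2}.
\end{equation}

Let $\cS_k$, $\Pi_k$, and $E_k$ belong to the cells of level $k$. The
spaces $\cS_k$ are nested. Let $\cQ_k$ be the set of the cubes
$Q=r_k(z+(0,1)^d)$, $z\in\mathbb{Z}^d$, for which $2Q$ meets $\Omega$.
The \emph{children} of $Q\in\cQ_k$ are the cubes $Q'\in\cQ_{k+1}$
contained in $Q$. They satisfy $7Q'\subseteq3Q$, and every cube in
$\cQ_{k+1}$ is a child of exactly one cube in $\cQ_k$. On $H^1(5Q)$ we use
the Hilbert norm given by
\begin{equation}\label{Qnorm}
\|v\|_Q^2=|v|_{1,5Q}^2+r_k^{-2}\|v\|_{0,5Q}^2,\quad Q\in\cQ_k .
\end{equation}
For the children of $Q$, one has $\|v\|_{Q'}\le b\,\|v\|_Q$.

For $Q\in\cQ_k$, we split the solutions (\ref{rhs}) as
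\begin{equation}\label{split}
\mu_k^{-1}u_c=W_Qc+Z_Qc,\qquad W_Qc=X_Qc+Y_Qc,
\end{equation}
where
\begin{displaymath}
Y_Qc=r_k^{-1-d/2}\,G_{5Q}\,g_{k+1}(c),\qquad
Z_Qc=\mu_k^{-1}G_{5Q}\sum_{i\ge k+2}b^{-si}g_i(c)
\end{displaymath}
are the local responses to the level $k+1$ and to the finer levels. The
remainder $X_Qc$ collects the effects of the coarser levels and of the
sources outside $5Q$. By construction,
\begin{equation}\label{sources}
LX_Qc\in\cS_k,\qquad LY_Qc,\ LW_Qc\in\cS_{k+1}\qquad\text{on }5Q .
\end{equation}
As $|g_i(c)|\le|c|$ pointwise, (\ref{local}) yields
\begin{equation}\label{YZ}
\|Y_Qc\|_Q\lesssim|c|,\qquad\|Z_Qc\|_Q\lesssim b^{-s}|c| .
\end{equation}
There is no such bound for $X_Qc$. On average, however, it is large only
in a few directions. Let $n_Q$ be the number of the singular values of
$W_Q:\R^m\to H^1(5Q)$ that exceed $4\Lambda$.

\begin{lemma}\label{average}
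There is a constant $C_0$, depending only on $\Omega$, $M$, and $b$, such
that all chains $Q_1\supset\cdots\supset Q_k$ of cubes $Q_i\in\cQ_i$
satisfy
\begin{equation}\label{averageest}
\sum_{i=1}^kn_{Q_i}\lesssim C_0+\ell^{d+1}k .
\end{equation}
\end{lemma}

\begin{proof}
Let $Q'$ be a child of $Q\in\cQ_i$, let
$\lambda=\mu_i/\mu_{i+1}=b^{s+1+d/2}$, and let $R$ be $\lambda$ times the
restriction from $5Q$ to $5Q'$. By (\ref{split}),
\begin{displaymath}
W_{Q'}=RW_Q+\Delta,\qquad\Delta=RZ_Q-Z_{Q'} .
\end{displaymath}
The norm of $R$ is at most $\lambda b$, and that of $\Delta$ is
$\lesssim b^{2+d/2}$ by (\ref{YZ}). For large $b$, they are therefore at
most $b^{2s}/4$ and $\Lambda$, respectively. The functions $v$ in the
range of $W_Q$ with $\Pi_{i+1}v=0$ on $7Q'$ form a subspace of
codimension at most $n$. By (\ref{sources}) and Lemma~\ref{decay}, with
$D=5Q'$ and $D'=7Q'$, the norm of $R$ on this subspace is
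$\lesssim\lambda b^{-2s}$, and thus at most $1/4$ for large $b$.
Lemma~\ref{A1} from the appendix now gives
\begin{displaymath}
n_{Q'}\le\Phi(W_Q)-\Phi(W_{Q'})+2sn\log b,
\end{displaymath}
with the nonnegative function $\Phi$ defined there. We sum this along the
chain. The numbers $n_{Q_1}$ and $\Phi(W_{Q_1})$ are bounded in terms of
$\Omega$, $M$, and $b$, and $2sn\log b\lesssim\ell^{d+1}$ by
(\ref{param}).
\end{proof}

The directions in which $X_Q$ is not small have to be given up. The
central observation is that each of them spoils only a bounded number of
the up to $b^d$ children of $Q$, whatever the coefficients are.

\begin{lemma}\label{step}
The children of $Q\in\cQ_k$ can be divided into good and bad ones, with
at most
\begin{equation}\label{NQ}
N_Q=2\cdot7^d\,(n_Q+n)
\end{equation}
bad children, such that the following holds. If $Q'$ is good and
$v\in H_0^1(\Omega)$ satisfies $Lv\in\cS_{k+1}$ on $5Q$, there is a
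$c\in\R^m$ with
\begin{equation}\label{stepest}
\|v-W_Qc\|_{Q'}\le b^{-s}\|v\|_Q,\qquad|c|\le2\Lambda\|v\|_Q .
\end{equation}
\end{lemma}

\begin{proof}
Let $r=r_k$ and $h=h_{k+1}$. Let $\cS_Q$ consist of the functions in
$\cS_{k+1}$ that vanish outside $5Q$, with the Hilbert norm
$\|y\|_*=r^{-1}\|y\|_0$.

We first show that the cell averages of $Y_Qc$ can be prescribed. For
$g\in\cS_Q$ and $z=G_{5Q}g$, (\ref{bubble}) gives
$\|g\|_0^2=a(z,E_{k+1}g)\lesssim h^{-1}|z|_1\|g\|_0$. Hence
\begin{displaymath}
(g,\Pi_{k+1}z)=a(z,z)\gtrsim|z|_1^2\gtrsim h^2\|g\|_0^2 .
\end{displaymath}
The operator $\Pi_{k+1}G_{5Q}$ thus has an inverse of norm
$\lesssim h^{-2}$ on $\cS_Q$. The cube $5Q$ contains exactly one cell of
level $k+1$ of each color. Every $g\in\cS_Q$ can therefore be written on
$5Q$ as $r^{-1-d/2}g_{k+1}(c)$, where $c$ depends linearly on $g$ and
$|c|=r^{1+d/2}h^{-d/2}\|g\|_0$. We obtain a linear map
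$J:\cS_Q\to\R^m$ of norm $\lesssim(r/h)^{2+d/2}=(b\ell)^{2+d/2}$ such
that, for large $b$,
\begin{equation}\label{J}
\Pi_{k+1}Y_QJy=y,\qquad|Jy|\le\Lambda\|y\|_* .
\end{equation}

Next we suppress $X_Q$. There is a subspace $F$ of $\R^m$ of codimension
at most $n_Q+n$ whose elements satisfy $\|W_Qc\|_Q\le4\Lambda|c|$ and
$\Pi_kX_Qc=0$ on $5Q$. For these, $\|X_Qc\|_Q\lesssim\Lambda|c|$ by
(\ref{YZ}). We apply Lemma~\ref{decay} on level $k$, with $D=3Q$ and
$D'=5Q$. For all children $Q'$, it yields
\begin{equation}\label{Xsmall}
\|X_Qc\|_{Q'}\lesssim b^{1-2s}\Lambda\,|c|,\quad c\in F .
\end{equation}

Let $\cY=\{y\in\cS_Q\,|\,Jy\in F\}$, and let $O$ be the orthogonal
projection of $\cS_Q$ onto the orthogonal complement of $\cY$. Its trace
is at most $n_Q+n$. The multiplication $\chi_{Q'}$ with the
characteristic function of $7Q'$ is another orthogonal projection in
$\cS_Q$. No cell belongs to more than $7^d$ of the cubes $7Q'$, so that
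\begin{displaymath}
\sum_{Q'}\operatorname{trace}(\chi_{Q'}O\chi_{Q'})\le7^d\,(n_Q+n).
\end{displaymath}
We call $Q'$ good if its term in this sum is at most $1/2$. At most $N_Q$
children are then bad.

If $Q'$ is good, $\chi_{Q'}(I-O)$ has an inverse of norm at most $2$ on
the range of $\chi_{Q'}$. Apply this inverse to $\chi_{Q'}\Pi_{k+1}v$,
and then $I-O$ to the result. This gives a $y\in\cY$ with
$y=\Pi_{k+1}v$ on $7Q'$ and $\|y\|_*\le2\|v\|_Q$. The vector $c=Jy$ lies
in $F$ and satisfies the second estimate in (\ref{stepest}). By
(\ref{J}), $\Pi_{k+1}(v-Y_Qc)=0$ on $7Q'$. Lemma~\ref{decay}, now on
level $k+1$, shows that
\begin{displaymath}
\|v-Y_Qc\|_{Q'}\lesssim b^{-2s}|v-Y_Qc|_{1,7Q'}
\lesssim b^{-2s}\Lambda\,\|v\|_Q .
\end{displaymath}
With (\ref{Xsmall}), we get
$\|v-W_Qc\|_{Q'}\lesssim b^{2d+5-2s}\|v\|_Q$. As $s\ge2d+6$, the first
estimate in (\ref{stepest}) follows for large $b$.
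\end{proof}

A good step gains so much that a small proportion of good steps in a
chain suffices. The two lemmas show that very few chains fall short of
this proportion.

\begin{theorem}\label{localapprox}
Let $j\ge1$ and $k=pj$. For each admissible form there is a set of at
most $C_1b^{3dj}$ exceptional cubes in $\cQ_k$, with $C_1$ depending only
on $\Omega$, $M$, and $b$, such that
\begin{equation}\label{localest}
\min_{c\in\R^m}\big(\|Gf-u_c\|_Q+\mu_k|c|\big)\lesssim r_k^{d+1}\|f\|_0
\end{equation}
holds for all other $Q\in\cQ_k$ and all $f\in\cS_j$.
\end{theorem}

\begin{proof}
Let $u=Gf$. For a cube $Q\in\cQ_i$ of any level, let $e(Q)$ be the
minimum of $\|u-u_c\|_Q+\mu_i|c|$. On the first level,
$e(Q)\lesssim b\,\|f\|_0$, and all children $Q'$ of any cube $Q$ satisfy
$e(Q')\le b\,e(Q)$.

Let $Q'$ be a good child of $Q\in\cQ_i$, let $i+1\ge j$, and let $c$ be a
minimizer for $Q$. The function
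\begin{displaymath}
v=u-\mu_iW_Qc=u-u_c+\mu_iZ_Qc
\end{displaymath}
satisfies $Lv\in\cS_{i+1}$ on $5Q$ and, for large $b$, $\|v\|_Q\le e(Q)$.
Let $c'$ be the vector assigned to $v$ by Lemma~\ref{step}, and let
$c''=c+c'/\mu_i$. Then $\mu_i|c''|\le3\Lambda e(Q)$ and
\begin{displaymath}
u-u_{c''}=(v-W_Qc')-\mu_iZ_Qc'' .
\end{displaymath}
By (\ref{stepest}), (\ref{YZ}), and $\mu_{i+1}\le b^{-s}\mu_i$, it follows
that $e(Q')\lesssim b^{1-s}\Lambda\,e(Q)$. For large $b$, thus
\begin{equation}\label{gain}
e(Q')\le b^{d+4-s}e(Q)=b\cdot b^{-p(d+2)}e(Q).
\end{equation}

We call $Q_k\in\cQ_k$ exceptional if the chain
$Q_1\supset\cdots\supset Q_k$ contains fewer than $2j$ good children.
Otherwise (\ref{gain}) applies in at least $j$ steps, and
$e(Q_k)\lesssim b^kb^{-(d+2)k}\|f\|_0$. This is (\ref{localest}).

To count the exceptional cubes, give each cube in $\cQ_1$ the mass one.
Let each cube $Q$ pass the fraction $1/(2b^d)$ of its mass to each of its
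good children and the fraction $1/(2N_Q)$ to each bad one. The total mass
does not increase from level to level, and an exceptional cube receives
at least the mass
\begin{displaymath}
b^{-2dj}\prod_{i=1}^k(2N_{Q_i})^{-1}.
\end{displaymath}
By Lemma~\ref{average}, and because $\ell$ grows only like $\log b$, the
sum of the numbers $2N_{Q_i}$ is for large $b$ at most $C_0'+b^{d/p}k$,
where $C_0'\lesssim C_0$. The inequality between the geometric and the
arithmetic mean gives
\begin{displaymath}
\prod_{i=1}^k2N_{Q_i}\le\big(b^{d/p}+C_0'/k\big)^k\le\exp(C_0')\,b^{dj}.
\end{displaymath}
There are hence at most $\exp(C_0')\,b^{3dj}\,\#\cQ_1$ exceptional cubes.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reconstruction}
\label{sec5}

From now on the parameters are fixed, and the constants may depend on
them and on $m$. Neither the exceptional cubes nor the vectors $c$ in
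(\ref{localest}) are known. We therefore need an error bound that can be
evaluated from the data alone. It holds for arbitrary right-hand sides
$f_1,\ldots,f_m\in L_2(\Omega)$ and data satisfying (\ref{data}). Let
$f_c$, $u_c$, and $\widetilde u_c$ be the linear combinations of the
$f_i$, $Gf_i$, and $\widetilde u_i$ with coefficients $c_i$.

Consider the cubes $Q$ of a grid of width $r\le1/15$ for which $2Q$ meets
$\Omega$. We write $Q'\sim Q$ if the closures of $Q'$ and $Q$ intersect,
in which case $3Q\subseteq5Q'$. Let $\varphi_Q$ be the multilinear hat
function that is one at the center of $Q$ and vanishes outside $2Q$.
These functions sum to one on $\Omega$. To each $Q$ we assign a vector
$c_Q\in\R^m$ and a number $\kappa_Q$, where $\kappa_Q=0$ unless
$5Q\subseteq\Omega$, and set
\begin{equation}\label{glue}
\widetilde w=\sum_Q\varphi_Q\widetilde z_Q,\qquad
\widetilde z_Q=\widetilde u_{c_Q}+\kappa_Q .
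\end{equation}
For a given $f\in L_2(\Omega)$, the residuals
\begin{equation}\label{residual}
\rho_Q=\frac1r\sum_{Q'\sim Q}\|\widetilde z_Q-\widetilde z_{Q'}\|_{0,3Q}
+r\|f-f_{c_Q}\|_{0,5Q}+r^{1+d/2}|\kappa_Q|+\frac\delta r\,|c_Q|
\end{equation}
are convex functions of these unknowns. They do not involve the
coefficients of the equation.

\begin{lemma}\label{reliable}
Let $0<\theta\le1$. For every choice of the unknowns,
\begin{equation}\label{reliableest}
\|Gf-\widetilde w\|_0\lesssim
\min\Big\{r^{-\theta}\sum_Q\rho_Q,\ \
r^{-1}\Big(\sum_Q\rho_Q^2\Big)^{1/2}\Big\},
\end{equation}
with a constant that depends only on $\Omega$, $M$, $m$, and $\theta$.
\end{lemma}

\begin{proof}
Let $z_Q=u_{c_Q}+\kappa_Q$ and $w=\sum_Q\varphi_Qz_Q\in H_0^1(\Omega)$.
Because $\|z_Q-\widetilde z_Q\|_0\lesssim\delta|c_Q|$, the norm
$\|w-\widetilde w\|_0$ is $\lesssim(\sum_Q\rho_Q^2)^{1/2}$. It remains to
estimate $Gf-w$.

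The function $z_Q$ solves the differential equation with the right-hand
side $f_{c_Q}+\gamma\kappa_Q$. For $Q'\sim Q$, let $y=z_{Q'}-z_Q$, and let
$g$ be the difference of the two right-hand sides. If $3Q$ is not
contained in $\Omega$, then $\kappa_Q=\kappa_{Q'}=0$. In either case,
$\chi^2y\in H_0^1(\Omega)$ for a cutoff function $\chi$ that is one on
$2Q$ and zero outside $3Q$. Testing with this function gives the
Caccioppoli inequality
\begin{displaymath}
|y|_{1,2Q}\lesssim r^{-1}\|y\|_{0,3Q}+r\|g\|_{0,3Q}
\lesssim\rho_Q+\rho_{Q'} .
\end{displaymath}
On $2Q\cap\Omega$, we have
$w-z_Q=\sum_{Q'\sim Q}\varphi_{Q'}(z_{Q'}-z_Q)$. The $H^1$-norm of $w-z_Q$
over this set is therefore $\lesssim\sum_{Q'\sim Q}\rho_{Q'}$. For
$v\in H_0^1(\Omega)$, it follows that
\begin{align*}
|a(w,v)-(f,v)|
&\le\sum_Q\big|a(w-z_Q,\varphi_Qv)
+(f_{c_Q}+\gamma\kappa_Q-f,\varphi_Qv)\big|\\
&\lesssim\sum_Q\sum_{Q'\sim Q}\rho_{Q'}\,|\varphi_Qv|_1 .
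\end{align*}
Now $|\varphi_Qv|_1\lesssim|v|_{1,2Q}+r^{-1}\|v\|_{0,2Q}$, and thus
$\sum_Q|\varphi_Qv|_1^2\lesssim r^{-2}|v|_1^2$. As $d\ge2$, the space
$H_0^1(\Omega)$ is embedded in $L_\varrho(\Omega)$ for
$d(1/2-1/\varrho)=1-\theta$. By H\"older's inequality, thus also
$|\varphi_Qv|_1\lesssim r^{-\theta}|v|_1$. These two bounds and the
stability of the problem (\ref{bvp}) prove (\ref{reliableest}).
\end{proof}

Conversely, the triangle inequality gives
\begin{equation}\label{efficient}
\rho_Q\lesssim\sum_{Q'\sim Q}\eta_{Q'},
\end{equation}
where the local errors
\begin{displaymath}
\eta_Q=\frac1r\,\|Gf-u_{c_Q}-\kappa_Q\|_{0,5Q}+r\|f-f_{c_Q}\|_{0,5Q}
+r^{1+d/2}|\kappa_Q|+\frac\delta r\,|c_Q|
\end{displaymath}
can be made small independently of each other. We use here the first of
the two bounds in (\ref{reliableest}), which tolerates the exceptional
cubes.

\begin{proof}[Proof of Theorem~\ref{main}]
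Let $\alpha=1/(2sp+d+2)$, and let $j$ be the largest integer with
$\delta^\alpha\le b^{-j}$. If $j<1$, we take $\widetilde G=0$. Otherwise
let $k=pj$ and $r=r_k$. For each element $f$ of an $L_2$-orthonormal basis
of $\cS_j$, minimize the convex and coercive function $\sum_Q\rho_Q$, and
let $\widetilde Gf$ be the resulting function (\ref{glue}). Extend
$\widetilde G$ linearly to $\cS_j$, and by zero to its orthogonal
complement. These are $\lesssim b^{dj}$ problems with $\lesssim b^{dpj}$
unknowns each.

To bound the minimum for such an $f$, we exhibit a competitor. If $Q$ is
not exceptional, let $\kappa_Q=0$ and let $c=c_Q$ be a minimizer in
(\ref{localest}). Write $f-f_c=g-g'$ on $5Q$, where $g\in\cS_k$ vanishes
outside $5Q$ and $g'=\sum_{i>k}b^{-si}g_i(c)$. Then
$r\|g'\|_{0,5Q}\lesssim\mu_k|c|$. From
\begin{displaymath}
\|g\|_0^2=(g,E_kg)=a(Gf-u_c,E_kg)+(g',E_kg)
\end{displaymath}
and (\ref{bubble}), one obtains
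$r\|g\|_0\lesssim\|Gf-u_c\|_Q+\mu_k|c|$. By (\ref{localest}), therefore
\begin{displaymath}
\eta_Q\lesssim r^{d+1}+\delta\,r^d\mu_k^{-1}.
\end{displaymath}
If $Q$ is exceptional, let $c_Q=0$. Let $\kappa_Q$ be the mean value of
$Gf$ over $5Q$ if $5Q\subseteq\Omega$, and zero otherwise. The Poincar\'e
inequality, (\ref{fried}), and (\ref{morrey}) give
\begin{displaymath}
\eta_Q\lesssim|Gf|_{1,15Q}+r\lesssim r^\beta .
\end{displaymath}
There are $\lesssim r^{-d}$ cubes, of which $\lesssim b^{3dj}$ are
exceptional. Since $r\le r^\beta\le b^{-(4d+2)j}$ and
$\mu_k^{-1}\lesssim b^{2sk}$, (\ref{efficient}) shows that
\begin{displaymath}
\min\sum_Q\rho_Q\lesssim r+\delta\mu_k^{-1}+b^{3dj}r^\beta
\lesssim b^{-(d+2)j}+\delta\,b^{2spj}\lesssim b^{-(d+2)j}.
\end{displaymath}
Lemma~\ref{reliable} with $\theta=1/p$ yields
$\|Gf-\widetilde Gf\|_0\lesssim b^{-(d+1)j}$ for each basis function, and
thus $\|G\Pi_j-\widetilde G\|\lesssim b^{-j}$. By (\ref{approx}) and
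duality, $\|f-\Pi_jf\|_{-1}\lesssim b^{-j}\|f\|_0$ for all
$f\in L_2(\Omega)$, so that also $\|G-G\Pi_j\|\lesssim b^{-j}$. As
$b^{-j}<b\,\delta^\alpha$, this proves (\ref{mainest}).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Randomization}
\label{sec6}

The right-hand sides (\ref{rhs}) serve all admissible forms at once. If
the equation is fixed before the right-hand sides are drawn, as in
\cite{BT} and \cite{BHT}, they need not be designed at all. Let
$\zeta=\sum_\nu\xi_\nu\psi_\nu$ be a Gaussian field on $\Omega$, with
independent standard normal $\xi_\nu$. We assume that, for some
$\sigma\in(0,1]$,
\begin{equation}\label{field}
\Ex\,|\zeta(x)|^2\lesssim1,\qquad
\Ex\,|\zeta(x)-\zeta(y)|^2\lesssim|x-y|^{2\sigma}.
\end{equation}
Then $\Psi z=\sum_\nu z_\nu\psi_\nu$ is a Hilbert--Schmidt operator from
the sequence space $l_2$ to $L_2(\Omega)$. We assume further that, for
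some $\tau>0$, every $f\in H^\tau(\Omega)$ has a representation
\begin{equation}\label{rich}
f=\Psi z,\qquad|z|\lesssim\|f\|_{H^\tau(\Omega)} .
\end{equation}
All Mat\'ern fields have these two properties. In this section the
constants may also depend on the field.

\begin{lemma}\label{lowrank}
There is an integer $n'$, depending only on $\Omega$, $M$, and $\sigma$,
such that for all sufficiently small $r$ and all cubes $Q$ as in
Section~{\rm\ref{sec5}} the operator
\begin{displaymath}
T_Q:l_2\to L_2(5Q)^2,\qquad T_Qz=(r^{-1}G\Psi z,\ r\Psi z),
\end{displaymath}
has Hilbert--Schmidt norm $\lesssim r^{1+(d+\sigma)/2}$ on a closed
subspace of codimension $n'$.
\end{lemma}

\begin{proof}
Let $\theta=\sigma/(4+d+2\sigma)$ and $3^\nu\le r^{-\theta}<3^{\nu+1}$. Let
$D_i=5\cdot3^iQ$, and let $\bar r\le5r^{1-\theta}$ be the side length of
$D=D_\nu$. We first require that $f=\Psi z$ have mean value zero over
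$D\cap\Omega$. By (\ref{field}), the map $z\mapsto f|_D$ then has
Hilbert--Schmidt norm $\lesssim\bar r^{\,d/2+\sigma}$. Write
$Gf=G_Df+v$. By (\ref{local}), the map $z\mapsto(r^{-1}G_Df,rf)|_{5Q}$ has
Hilbert--Schmidt norm
\begin{displaymath}
\lesssim r^{-1}\bar r^{\,2+d/2+\sigma}\lesssim r^{1+(d+\sigma)/2}.
\end{displaymath}

The function $v$ satisfies $Lv=0$ on $D$. Equip $H^1(D_i)$ with the norm
that is scaled by $3^ir$ as in (\ref{Qnorm}). On the functions
$v\in H_0^1(\Omega)$ with $Lv=0$ on $D$, the restriction from $D_{i+1}$ to
$D_i$ has norm at most $3$. We apply Lemma~\ref{decay} to the grid that
divides $D_i$ into $\ell^d$ cells, with a new $\ell$. It shows that the
restriction has norm at most $Cq^\ell$ on a subspace of codimension at
most $(3\ell)^d$. Choose $\ell$ such that
$3Cq^\ell\le3^{-2(d+3)/\theta}$. By Lemma~\ref{A2}, the restriction from
$D$ to $5Q$ has norm $\lesssim r^{d+3}$ after $2(3\ell)^d$ further
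continuous linear conditions have been imposed. As the norm of $v$ on $D$
is $\lesssim r^{-1}\|f\|_0$, then
$r^{-1}\|v\|_{0,5Q}\lesssim r^{d+2}\|\Psi z\|_0$. Since $\Psi$ is a
Hilbert--Schmidt operator, the lemma holds with $n'=2(3\ell)^d+1$.
\end{proof}

\begin{theorem}\label{random}
Let $f_1,\ldots,f_m$ be $m=n'+2$ independent samples of the field. There
is a rule that assigns an operator $\widetilde G$ of finite rank to the
$f_i$, $\widetilde u_i$, and $\delta$ and has the following property. For
each admissible form there is a random variable $\mathcal{C}$ with
$\Ex\,\mathcal{C}\lesssim1$ such that, almost surely,
\begin{equation}\label{randomest}
\|G-\widetilde G\|\le\mathcal{C}\,\delta^\alpha,\qquad
\alpha=\frac{\sigma}{4(d+3)(d+\tau+1)},
\end{equation}
holds for all $\delta>0$ and all data satisfying {\rm(\ref{data})}.
\end{theorem}

\begin{proof}
Let $r$ be the smallest power of two with $\delta\le r^{d+3}$. If $r$ is
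too large for Lemma~\ref{lowrank}, let $\widetilde G=0$. Otherwise let
$\widetilde w(f)$ be the function (\ref{glue}) that belongs to a minimizer
of $\sum_Q\rho_Q^2$.

Let $f=\Psi z$. For a cube $Q$, split $l_2$ into the subspace from
Lemma~\ref{lowrank} and its orthogonal complement, and let $z_1$ be the
component of $z$ in the complement. In an orthonormal basis adapted to
this splitting, the coefficients of the samples are again independent and
standard normal. Let $\Xi$ be the $n'\times m$ matrix of those that belong
to the complement. As in \cite{HMT}, we take
\begin{displaymath}
c_Q=\Xi^T(\Xi\Xi^T)^{-1}z_1,\qquad\kappa_Q=0 .
\end{displaymath}
The inverse Wishart matrix $(\Xi\Xi^T)^{-1}$ has the mean
$I/(m-n'-1)=I$, so that $\Ex\,|c_Q|^2\le|z|^2$. In $f-f_{c_Q}$, the
components in the complement cancel. The remaining coefficients of the
samples are independent of $c_Q$. Lemma~\ref{lowrank} therefore gives
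\begin{displaymath}
\Ex\big(r^{-2}\|Gf-u_{c_Q}\|_{0,5Q}^2+r^2\|f-f_{c_Q}\|_{0,5Q}^2\big)
\lesssim r^{2+d+\sigma}|z|^2 .
\end{displaymath}
The last term in $\eta_Q$ is at most $r^{d+2}|c_Q|$. By (\ref{efficient})
and the second bound in (\ref{reliableest}),
$\|Gf-\widetilde w(f)\|_0$ is bounded by a random variable with mean
$\lesssim r^{\sigma/2}|z|$. This variable depends on $r$, but not otherwise
on $\delta$ or on the errors in the data.

Let the $e_\nu$, $\nu\in\mathbb{Z}^d$, be the real orthonormal
trigonometric functions on a cube that contains $\overline\Omega$, and let
\begin{displaymath}
\widetilde Gf=\sum_{|\nu|\le K}(f,e_\nu)\,\widetilde w(e_\nu),
\qquad K=r^{-\sigma/(2(d+\tau+1))}.
\end{displaymath}
The truncation of the Fourier series of $f$ causes an error
$\lesssim K^{-1}\|f\|_0$ in $H^{-1}(\Omega)$. By (\ref{rich}), thus
$\|G-\widetilde G\|\le\mathcal{C}_rK^{-1}$, where
\begin{displaymath}
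\Ex\,\mathcal{C}_r\lesssim1+K^{d+\tau+1}r^{\sigma/2}=2 .
\end{displaymath}
The sum of the variables $\mathcal{C}_rK^{-1/2}$ over all the considered
powers of two has a bounded mean. Since $K^{-1/2}\lesssim\delta^\alpha$,
this proves (\ref{randomest}).
\end{proof}

By Markov's inequality, the error is $\lesssim\delta^\alpha/\eta$ with
probability at least $1-\eta$. The same samples serve for all accuracies,
and in this version the exponent does not depend on the contrast.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Appendix. Two estimates for singular values}
\setcounter{theorem}{0}
\setcounter{equation}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\renewcommand{\theequation}{A.\arabic{equation}}

We collect here the linear algebra that was used above. For a linear map
$W$ between inner product spaces and a finite dimensional subspace $F$,
let $\vol(W|F)$ be the product of the singular values of the restriction
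of $W$ to $F$. This is the factor by which $W$ changes volumes in $F$. It
is multiplicative under composition and increases if $\|Wx\|$ increases
for all $x\in F$.

We say that $R$ is of type $(\Gamma,\vartheta,n)$, where
$0<\vartheta\le\Gamma$, if its norm is at most $\Gamma$, and at most
$\vartheta$ on a subspace of codimension at most $n$. By the min-max
principle, at most $n$ singular values of a restriction of such a map
exceed $\vartheta$. Therefore
\begin{equation}\label{vol}
\vol(R|F)\le\vartheta^{\dim F}(\Gamma/\vartheta)^n .
\end{equation}
For a map $W$ on $\R^m$ with singular values $\sigma_i$ and a given
$\Lambda>0$, let
\begin{displaymath}
\Phi(W)=\sum_{\sigma_i>4\Lambda}\log\frac{\sigma_i}{4\Lambda}.
\end{displaymath}

\begin{lemma}\label{A1}
Let $W'=RW+\Delta$, where $R$ is of type $(\Gamma,1/4,n)$ on the range of
$W$ and $\Delta$ has norm at most $\Lambda$. The number $n'$ of the
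singular values of $W'$ that exceed $4\Lambda$ then satisfies
\begin{displaymath}
n'\le\Phi(W)-\Phi(W')+n\log(4\Gamma).
\end{displaymath}
\end{lemma}

\begin{proof}
The case $n'=0$ is trivial. Otherwise let $F$ be spanned by the right
singular vectors that belong to these singular values. For $c\in F$, we
have $\|\Delta c\|\le\|W'c\|/4$ and thus $\|W'c\|\le\frac43\|RWc\|$. By
(\ref{vol}),
\begin{displaymath}
(4\Lambda)^{n'}\exp\Phi(W')=\vol(W'|F)\le3^{-n'}(4\Gamma)^n\vol(W|F).
\end{displaymath}
The last factor is bounded by the product of the $n'$ largest singular
values of $W$, and thus by $(4\Lambda)^{n'}\exp\Phi(W)$. It remains to take
logarithms and to use $\log3>1$.
\end{proof}

\begin{lemma}\label{A2}
A product $R$ of $\nu$ maps of type $(\Gamma,\vartheta,n)$, $n\ge1$, has
norm at most $(\Gamma\vartheta)^{\nu/2}$ on a closed subspace of
codimension less than $2n$.
\end{lemma}

\begin{proof}
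By (\ref{vol}), $\vol(R|F)\le(\Gamma\vartheta)^{n\nu}$ if $\dim F=2n$. The
quadratic form $\|Rx\|^2-(\Gamma\vartheta)^\nu\|x\|^2$ can therefore be
positive definite only on subspaces of dimension less than $2n$. Take such
a subspace of maximal dimension. On its orthogonal complement with respect
to this form, the form is nonpositive.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
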